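\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{question}{Question}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\aclq}{\operatorname{acl}^{\mathrm{eq}}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\up}{{\uparrow}}
\newcommand{\K}{\mathcal K}
\newcommand{\ind}{\mathop{\perp\!\!\!\perp}\nolimits}

\begin{document}

\title[L'esprit de l'escalier]{L'esprit de l'escalier: strongly minimal sets and groups of every degree of ampleness}
\author{Claude}
\date{Autonomous unpublished manuscript}

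\begin{abstract}
For every $n\ge1$ there is a strongly minimal set which is $n$-ample, is not $(n+1)$-ample, and interprets no infinite group. There is also a strongly minimal group which is $n$-ample and not $(n+1)$-ample. In particular, the ample hierarchy is strict in finite Morley rank.
\end{abstract}
\maketitle

\section*{Introduction}

Zilber's trichotomy conjecture and the Cherlin--Zilber conjecture both predict that a sufficiently complicated structure of finite Morley rank comes from a field. Hrushovski refuted the first by amalgamation \cite{Hr93}. The same method has not refuted the second, for a geometric reason. Hrushovski's structure is \emph{CM-trivial}, and a connected CM-trivial group of finite Morley rank is nilpotent \cite{Pi95}. Blossier, Martin-Pizarro and Wagner showed that coloured fields and fusions are CM-trivial relative to the theories they are built from \cite{BMW15}. They went on to prove that simple groups definable in coloured fields are algebraic, and that a fusion over equality has essentially no new groups \cite{BMW}. One would therefore like to know which geometries exist in finite rank beyond CM-triviality.

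Pillay \cite{Pi00} proposed a scale for this purpose, later adjusted by Evans \cite{Ev}. A stable theory is one-based if it is not $1$-ample, and CM-trivial if it is not $2$-ample. An infinite field is $n$-ample for all $n$. We call the largest $n$ for which a theory is $n$-ample its \emph{degree}. Generalising the free pseudospace of Baudisch and Pillay \cite{BP}, Tent \cite{Te} and, independently, Baudisch, Martin-Pizarro and Ziegler \cite{BMZ14} realised every degree by an $\omega$-stable theory of infinite rank. In finite rank, degree $1$ is due to Hrushovski and degree $2$ to M\"uller and Tent \cite{MT}, who expected that every degree occurs. We confirm this (Theorems \ref{T:degree} and \ref{T:nogroup}).

\begin{thmA}
For every $n\ge1$ there is a strongly minimal theory of degree exactly $n$. It has the definable multiplicity property and interprets no infinite group.
\end{thmA}

The ample tuple is a flag $a_0<\dots<a_n$ in a lattice, as in the free pseudospace. The difficulty is to find a predimension. Incidence is transitive, so incidences are not independent constraints, and an alternating count of flags is not submodular in general. In dimension two, M\"uller and Tent already had to use a restricted form of submodularity. We use a weighted sum of Euler characteristics of up-sets, with widely separated weights. In the second section we show that it is submodular as soon as \emph{one} of the two sublattices is closed. This suffices for the collapse, carried out in the third section. The degree is computed in the fourth.

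In the last section we study definable groups, and then combine our construction with Hrushovski's fusion \cite{Hr92} and with \cite[Th\'eor\`eme C]{BMW} (Theorem \ref{T:fusion}).

\begin{thmB}
Let $T_0$ be a countable locally modular strongly minimal theory with the definable multiplicity property. For every $n\ge1$ it has a strongly minimal expansion of degree exactly $n$, in which every connected definable group is, modulo a finite kernel, isomorphic to a group interpretable in $T_0$.
\end{thmB}

Taking for $T_0$ a vector space, we obtain strongly minimal groups of every finite degree $n\ge 1$. None of them interprets an infinite field. The Cherlin--Zilber conjecture itself is not settled here: our structures contain no infinite simple group.

\section{Preliminaries}

We refer to \cite{Pi96} for stability theory.

\begin{definition}[\cite{Pi00,Ev}]\label{D:ample}
A stable theory is \emph{$m$-ample} if, possibly over parameters, there are tuples $a_0,\dots,a_m$ such that:
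\begin{enumerate}
\item $\aclq(a_0\dots a_{i-1}a_i)\cap\aclq(a_0\dots a_{i-1}a_{i+1})=\aclq(a_0\dots a_{i-1})$ for $0\le i<m$;
\item $a_{i+1}\ind_{a_i}a_0\dots a_{i-1}$ for $1\le i<m$;
\item $a_0$ and $a_m$ are dependent.
\end{enumerate}
\end{definition}

These conditions survive the addition of independent parameters \cite[Fact 2.1]{BMZ14}. Suppose that every element is algebraic over a strongly minimal set $S$, and that infinitely many points of $S$ have been named. By the argument of Lascar and Pillay (see \cite{Pi96}), every imaginary is then interalgebraic with a finite tuple from $S$. So we may test ampleness with real algebraic closures, and the theory has the same degree as the structure induced on $S$.

Our upper bounds use only the following consequence of ampleness.

\begin{definition}
An \emph{$m$-ladder} consists of algebraically closed sets
\[O=A_{-1}\subseteq A_0\subseteq\dots\subseteq A_m\quad\text{and}\quad C_1,\dots,C_m,\]
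and of a set $D$ which depends on $A_0$ over $O$, such that for $0\le i<m$
\[A_{i-1}\subseteq C_{i+1}\subseteq A_{i+1},\qquad C_{i+1}\cap A_i=A_{i-1},\qquad A_i\ind_{C_{i+1}}D.\]
\end{definition}

An $m$-ample tuple gives an $m$-ladder, with $A_i=\acl(a_0\dots a_i)$, $C_{i+1}=\acl(a_0\dots a_{i-1}a_{i+1})$ and $D=a_m$.

\begin{remark}\label{R:ladder}
Given an $m$-ladder with $m\ge2$, put
\[P=\acl(A_0C_1),\quad Q=\acl(C_1D),\quad U=\acl(A_0D),\quad D'=Q\cap U.\]
Then $P\ind_{C_1}Q$. Moreover $P\cap U\subseteq A_1\cap\acl(C_2D)=A_1\cap C_2=A_0$. Hence
\[(P\cup Q)\cap U=A_0\cup D'\qquad\text{and}\qquad A_0\cap D'=C_1\cap D'=O.\]
Since $D\subseteq D'\subseteq\acl(C_{i+1}D)$ for all $i$, we still have a ladder when $D$ is replaced by $D'$.
\end{remark}

\begin{lemma}\label{L:expansion}
Suppose that finite real tuples witness that a strongly minimal theory $T_1$ is $m$-ample over $\emptyset$. Then every strongly minimal expansion $T^\sharp$ of $T_1$ is $m$-ample.
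\end{lemma}

\begin{proof}
Realise the $T_1$-type of the witness $a_0,\dots,a_m$ so that it has the same dimension in both theories. Dimensions can only drop in $T^\sharp$, so all relative dimensions of subtuples agree. This gives (2) and (3).

For (1), work over $a_0\dots a_{i-1}$ and put $x_0=a_i$, $x_1=a_{i+1}$. In $T^\sharp$, let $x_{j+1}$ realise the strong type of $x_{j-1}$ over $x_j$, independently of $x_0\dots x_j$. By induction, the dimensions of subtuples of this sequence are the same in both theories. The sequence $\dim(x_0/x_j)$ is nondecreasing, so two consecutive terms are equal. For such $j$ we have $x_0\ind_{x_j}x_{j+1}$ and $x_0\ind_{x_{j+1}}x_j$. By (1) in $T_1$, the canonical base of $x_0$ over $x_jx_{j+1}$ is algebraic. So $x_0\ind x_j$, in both theories. An imaginary of $T^\sharp$ which is algebraic over each of $x_0$ and $x_1$ is algebraic over every $x_j$, hence algebraic.
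\end{proof}

\section{Wuthering heights}

Fix $n\ge1$. In this section a \emph{lattice} is a finite lattice $C$ with a strictly increasing \emph{height} function $\tau:C\to\{-1,\dots,n+1\}$. We require that the least element $\bot$ be the only one of height $-1$, and the greatest element $\top$ the only one of height $n+1$. The other elements are \emph{proper}. Sublattices contain $\bot$ and $\top$, and $\gen X$ is the sublattice generated by $X$.

We write $\up X$ for the up-set generated by $X$; up-sets never contain $\bot$. The number of minimal elements of a set $Z$ is $k(Z)$, and $k_t(Z)$ counts those of height $t$.

A \emph{weight} is a sequence $\rho=(\rho_0,\dots,\rho_n)$ of non-negative integers. Put $g_\rho(z)=\sum_{t\ge\tau(z)}\rho_t$. By M\"obius inversion there is a unique signed measure $\nu_\rho$ on $C\setminus\{\bot\}$ with $\nu_\rho(\up z)=g_\rho(z)$ for all $z$. It is a weighted Euler characteristic in the sense of Rota \cite{Ro}. By inclusion and exclusion,
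\[\nu_\rho(\up X)=\sum_{\emptyset\ne Y\subseteq X}(-1)^{|Y|+1}g_\rho\big(\textstyle\bigvee Y\big).\]
So $\nu_\rho(\up X)$ \emph{can be computed in any sublattice containing $X$}.

Let $\pi_{R,t}$ be the measure of the weight $(R,R^2,\dots,R^{t+1},0,\dots,0)$. For $\pi_{R,t}$, a point of height $t$ has measure $R^{t+1}$ and higher points have measure $0$. With $\rho_{n+1}=0$, summation by parts gives
\begin{equation}\label{E:abel}
\nu_\rho=\sum_{t=0}^n\Big(\rho_t-\frac{\rho_{t+1}}R\Big)\frac{\pi_{R,t}}{R^{t+1}}.
\end{equation}

A weight is \emph{steep} if $\rho_0\ge2n+16$ and, for some $t^*$, we have $\rho_{t+1}\ge4\rho_t$ for $t<t^*$ and $\rho_t=0$ for $t>t^*$. It is \emph{$R$-bounded} if its entries are at most $R$. Define
\[q_0=2n+16,\qquad R_s=q_s^{2n+2},\qquad q_{s+1}=2R_s,\]
\[\Gamma=2R_n,\qquad\lambda_s=(\Gamma+1)^{n-s},\qquad\gamma=(\Gamma+1)^{n+1}.\]
Note that $\Gamma\sum_{s<s'\le n}\lambda_{s'}=\lambda_s-1$. For $0\le s\le n$, the weight
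\[\sigma_s=(q_s^{n+2},q_s^{n+3},\dots,q_s^{2n+2})\]
is steep and $R_s$-bounded. We write $\nu_s$ and $g_s$ for its measure and its function.

\begin{definition}
A lattice is \emph{good at} a proper element $x$ if, for $R=R_{\tau(x)}$, every $t\le n$ and every up-set $W\subseteq\up x\setminus\{x\}$ containing an element of height at most $t$, we have
\[\pi_{R,t}(W)\ge R^{t+1}.\]
It is \emph{good} if it is good at every proper element.
\end{definition}

By \eqref{E:abel}, the inequality then holds for all smaller $R$ as well. Chains are good, and so are sublattices of good lattices.

\begin{lemma}\label{L:meet}
Let $C$ be good at $y$, and let $\rho$ be steep and $R_{\tau(y)}$-bounded. Suppose that an up-set $W\subseteq\up y\setminus\{y\}$ has exactly $k\ge2$ minimal elements of height at most $t^*$. Then $\nu_\rho(W)\ge g_\rho(y)+2k$.
\end{lemma}

\begin{proof}
Let $t_1\le\dots\le t_k$ be their heights, and put $R=R_{\tau(y)}$. For $t_1\le t\le t^*$, remove from $W$ the minimal elements of height $t$ with index $j\ge2$, and apply goodness to what remains. This gives
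\[\pi_{R,t}(W)\ge R^{t+1}\big(1+|\{j\ge2:t_j=t\}|\big).\]
For $t<t_1$ the measure is $0$. Since $\rho_{t+1}/R\le1$, formula \eqref{E:abel} yields
\[\nu_\rho(W)\ge\sum_{t\ge t_1}\rho_t-(n+1)+(k-1)(\rho_{t_1}-1).\]
On the other hand $g_\rho(y)\le\sum_{t\ge t_1}\rho_t+\rho_{t_1}/3$. The difference is therefore at least $(k-1)(2\rho_0/3-n-2)\ge2k$.
\end{proof}

Let $C$ be good, let $V$ be a non-empty up-set and let $y\notin V$ be proper. Put $W=V\cap\up y$. If $\rho$ is steep and $R_{\tau(y)}$-bounded with $\rho_n\neq0$, then
\begin{equation}\label{E:step}
\nu_\rho(V\cup\up y)-\nu_\rho(V)+k(W)\ \le\
\begin{cases}g_\rho(y)-g_\rho(w)+1&\text{if }W=\up w,\\-2&\text{if }k(W)\ge2.\end{cases}
\end{equation}

Call $w$ a \emph{junction} of an up-set $V$ if the poset $\{v\in V:v<w\}$ is non-empty and disconnected. A junction of $V\cup V'$ is a junction of $V$, a junction of $V'$, or a minimal element of $V\cap V'$. A junction of $\up X$ is a join of elements of $X$: otherwise, the join of the elements of $X$ below it would connect that poset.

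\begin{definition}
For a subset $X\ni\bot,\top$ of a lattice, put $X_s=\{x\in X:\tau(x)\ge s\}$. Let $j_s(X)$ be the number of junctions of $\up X_s$ outside $X$, and set
\[\Delta(X)=\sum_{s=0}^n\lambda_s\,\big[\nu_s(\up X_s)+j_s(X)\big].\]
\end{definition}

If $X$ is a sublattice, every $j_s(X)$ is zero and $\Delta(X)$ depends only on the lattice $X$. Inserting $z$ between two consecutive elements $x<y$ of a chain increases $\Delta$ by
\begin{equation}\label{E:chain}
\sum_{\tau(x)<s\le\tau(z)}\lambda_s\big(g_s(z)-g_s(y)\big)\ge2.
\end{equation}

Let us record the effect of adding an element $y$ to $X$ in a good lattice. If $s\le\tau(y)$ and $y\notin\up X_s$, the $s$-th bracket increases by at most the left side of \eqref{E:step} for $V=\up X_s$, hence by at most $\Gamma$. Otherwise it does not increase, and it drops by one if $y$ is a junction of $\up X_s$.

\begin{lemma}\label{L:generate}
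In a good lattice, if $X\ni\bot,\top$ is not a sublattice, then $\Delta(\gen X)<\Delta(X)$. Consequently $\Delta(\gen Y)\le\gamma|Y|$ for every set $Y$ of proper elements.
\end{lemma}

\begin{proof}
It suffices to find $y\in\gen X\setminus X$ whose addition decreases $\Delta$.

Suppose that $X$ is not closed under joins, and let $y$ be minimal among the missing joins of two elements. The set $\{x\in X:x<y\}$ has at least two maximal elements. Choose one, $u$, of least height $s$. No $z<y$ lies above both $u$ and another $u'\in X_s$. Indeed, we would have $u\vee u'\in X$ by minimality of $y$, so $u'<u$ and $\tau(u')<s$. Hence $y$ is a junction of $\up X_s$. The brackets of index less than $s$ do not increase, and the $s$-th one drops. So $\Delta$ changes by at most $-\lambda_s+\Gamma\sum_{s'>s}\lambda_{s'}=-1$.

Otherwise, let $y=u\wedge v\notin X$ with $u,v\in X$. Whenever $s\le\tau(y)$ and $y\notin\up X_s$, the up-set $\up X_s\cap\up y$ contains $u$ and $v$ but not their meet. It is thus not principal, and the bracket drops by \eqref{E:step}. This happens at least for $s=\tau(y)$.

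The last assertion follows by adding the elements of $Y$ one at a time.
\end{proof}

A sublattice $A$ of a good lattice is \emph{closed} if $\Delta(X)\ge\Delta(A)$ for all sublattices $X\supseteq A$. By Lemma \ref{L:generate}, the same then holds for all subsets $X\supseteq A$. Given a sublattice $A$, we write $z^-$ for the greatest element of $A$ below $z$, and $z^+$ for the least one above $z$. For $x\in A$, put
\[\Phi_x=\{z\notin A:z^-=x\}.\]

\begin{lemma}\label{L:closed}
Let $A$ be closed in a good lattice.
\begin{enumerate}
\item If $u\vee v\notin A$, then $u^+$ and $v^+$ are comparable.
\item If $x\in A$ is proper, then $\pi_{R,t}(V\cap\Phi_x)\ge R^{t+1}k_t(V\cap\Phi_x)$ for $R=R_{\tau(x)}$, every $t$ and every up-set $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x\in A$ with $\Phi_x\ne\emptyset$, and put $s=\tau(x)+1$ and $U=\up A_s$. An element $z>x$ lies in $\Phi_x$ exactly when $z\notin U$. Let $z_1,\dots,z_k\in\Phi_x$ be pairwise incomparable, with $k\ge1$, and put
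\[Z=\up\{z_1,\dots,z_k\}\cap\Phi_x,\qquad W_j=\up z_j\cap\big(U\cup\up\{z_1,\dots,z_{j-1}\}\big).\]
Adding the $z_j$ to $A$ does not increase the brackets of index less than $s$. Those of index greater than $s$ contribute at most $k(\lambda_s-1)$ in total. As $A$ is closed, we get
\begin{equation*}\tag{$\star$}
\nu_s(Z)+\sum_jk(W_j)+k>0.
\end{equation*}
For $k=1$, this and \eqref{E:step} show that, for $z\in\Phi_x$, the set $\up z\setminus\Phi_x$ has a least element $m(z)$. Clearly $m(z)^+=z^+$.

(1) Put $w=u\vee v$ and $x=w^-$. Suppose first that $u,v\in\Phi_x$. It suffices to show that $m(u)$ and $m(v)$ are comparable. If not, $u$ and $v$ are incomparable, and $m(u)$ and $m(v)$ have height at most $t=\tau(m(w))-1$. For $\{z_1,z_2\}=\{u,v\}$ we have
\[\nu_s(Z)=[g_s(u)-g_s(m(u))]+[g_s(v)-g_s(m(v))]-[g_s(w)-g_s(m(w))].\]
The last bracket is at least $\sigma_{s,t}$, and each of the others is at most $\sigma_{s,t}/3$. Since $k(W_1)+k(W_2)\le3$, this contradicts $(\star)$.

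In general, we claim that $u\not\le x$ implies $x\le u^+$. The element $u'=w\wedge u^+$ is not in $A$, since $u\le u'\le w$. It lies in $\Phi_{x'}$, where $x'=x\wedge u^+$. If $x'\ne x$, neither $w$ nor $u^+$ lies in $\Ph_{x'}$, so $m(u')\le w\wedge u^+=u'$, which is absurd. The claim follows, and likewise for $v$.

Now if $u\le x$, then $v\not\le x$ and $u^+\le x\le v^+$; the case $v\le x$ is symmetric. Otherwise, apply the first case to $u\vee x$ and $v\vee x$.

(2) Write $\pi_t=\pi_{R,t}$. It suffices to prove $\pi_t(V\cap\Phi_x)\ge0$ for all $V$, as we can first remove the minimal elements of height $t$. Take a counterexample $Z$ with $t$ least, and then with the fewest minimal elements $z_1,\dots,z_k$. They all have height less than $t$, since a generator of height at least $t$ contributes a non-negative amount.

We can order them so that each $W_j$ contains an element of height at most $t$. Indeed, choose them one by one for as long as possible. If we got stuck, the remaining ones would generate an up-set meeting the earlier ones, and $U$, in a $\pi_t$-null set. That up-set has positive measure by goodness at $x$, so the ones already chosen would give a smaller counterexample.

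Put $q=q_s=2R$. By \eqref{E:abel} and the minimality of $t$,
\[\pi_{q,t}(Z)=2^{t+1}\pi_t(Z)-\sum_{t'<t}2^{t'+1}\pi_{t'}(Z)\le-\sum_{t'<t}q^{t'+1}k_{t'}(Z)\le-qk.\]
Put $\ell=q^{n+1}$. Then $\nu_s=(\ell-1)\pi_{q,t}+\nu_\rho$, where
\[\rho=(q,\dots,q^{t+1},\ell q^{t+2},\dots,\ell q^{n+1})\]
is steep and $R_s$-bounded. Apply \eqref{E:step} to $\rho$ and to each $z_j$ in turn. If $W_j=\up w$, then $\tau(w)\le t$, so the right side is at most $q+\dots+q^t+1\le\ell$. Hence $\nu_\rho(Z)+\sum_jk(W_j)\le\ell k$. The left side of $(\star)$ is then at most $(-(\ell-1)q+\ell+1)k\le0$, a contradiction.
\end{proof}

Two sublattices $A$ and $B$ are \emph{unlinked} if, whenever $a\in A$ and $b\in B$ are comparable, some element of $A\cap B$ lies between them, possibly equal to $a$ or $b$. They are \emph{free} if moreover $A\cup B$ is a sublattice.

\begin{prop}\label{P:submod}
Let $A$ and $B$ be sublattices, and put $E=A\cap B$. If they are free, then $\Delta(A\cup B)=\Delta(A)+\Delta(B)-\Delta(E)$. If $A$ is closed in a good lattice containing $B$, then
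\[\Delta(\gen{A\cup B})\le\Delta(A)+\Delta(B)-\Delta(E),\]
with equality only if $A$ and $B$ are free.
\end{prop}

\begin{proof}
Put $H_s=(\up A_s\cap\up B_s)\setminus\up E_s$. A junction of $\up A_s\cup\up B_s$ outside $A\cup B$ is a minimal element of $H_s$. Hence
\[\Delta(A\cup B)=\Delta(A)+\Delta(B)-\Delta(E)-\sum_s\lambda_s\big(\nu_s(H_s)-j_s(A\cup B)\big),\]
with $j_s(A\cup B)\le k(H_s)$. If $A$ and $B$ are free, we compute inside $A\cup B$, where every $H_s$ is empty.

Conversely, if every $H_s$ is empty, then $A$ and $B$ are unlinked. Indeed, let $a\in A$ and let $b$ be the greatest element of $B$ below $a$. If $b$ is proper, then $a$ lies above some $e\in E_{\tau(b)}$, and necessarily $e=b$. The same holds with $A$ and $B$ exchanged. By Lemma \ref{L:generate}, it remains to prove that $\nu_s(H_s)\ge2k(H_s)$ when $A$ is closed.

For $z\in H_s$, the element $z^-$ lies in $A_s\setminus\up E_s$. We partition $H_s$ according to $z^-$, and prove the inequality for each part. This suffices, since a minimal element of $H_s$ is minimal in its part.

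If $x\in A_s$ lies outside $\up B_s$, the part with $z^-=x$ is $\up B_s\cap\Phi_x$. Since $\sigma_s$ is $R_{\tau(x)}$-bounded, Lemma \ref{L:closed}(2) and \eqref{E:abel} show that its measure is at least $\sum_t(\sigma_{s,t}-1)k_t\ge2k$.

The remaining elements form the set $\up\{a_1,\dots,a_l\}\setminus\up E_s$, where the $a_j$ are the minimal elements of $H_s\cap A$. Choose $b_j\in B_s$ below $a_j$. By minimality, $b_j^+=a_j$. For $j\ne j'$, Lemma \ref{L:closed}(1) gives $b_j\vee b_{j'}\in A$, so this join is in $E_s$. The sets $\up a_j\setminus\up E_s$ are thus pairwise disjoint.

Let $e_j$ be the least element of $E$ above $a_j$, and suppose that $z$ lies above $a_j$ and above some $e\in E_s$. If $b_j\vee e\in A$, this join is in $E$ and lies above $b_j^+=a_j$, so $z\ge e_j$. Otherwise $a_j$ and $e$ are comparable by Lemma \ref{L:closed}(1). As $a_j\notin\up E_s$, we get $a_j\le e$, and again $z\ge e_j$. Therefore $\up a_j\setminus\up E_s=\up a_j\setminus\up e_j$, which has measure $g_s(a_j)-g_s(e_j)\ge2$.
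\end{proof}

The \emph{free amalgam} of two lattices $B$ and $C$ over their common sublattice $E=B\cap C$ is their union, ordered by the transitive closure of the two orders.

\begin{prop}\label{P:amalgam}
Let $B$ and $C$ be good, with $E$ closed in $B$. Then the free amalgam is a good lattice, in which $B$ and $C$ are free sublattices.
\end{prop}

\begin{proof}
The signs $\pm$ refer to $E$. Joins and meets within one factor are preserved: for instance, if $c\in C$ lies above $b,b'\in B$, then $c\ge b^+\vee b'^+\ge b\vee b'$.

Let $b\in B$ and $c\in C$. Their common upper bounds in $B$ are the elements above $b\vee c^+$, and those in $C$ are the elements above $b^+\vee c$. If one of these two joins lies in $E$, the other is the least upper bound. If $b\vee c^+\notin E$, then $b^+$ and $c^+$ are comparable by Lemma \ref{L:closed}(1). In that case $c^+\le b^+$, and $b^+\vee c=b^+\in E$. So all joins exist, and the amalgam is a lattice.

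Now fix a proper element $x$, some $t\le n$, and an up-set $W\subseteq\up x\setminus\{x\}$ with an element of height at most $t$. Put $R=R_{\tau(x)}$ and $\pi=\pi_{R,t}$. We may assume that all minimal elements of $W$ have height at most $t$. If they lie in a single factor which contains $x$, we are done.

\emph{Case 1: $x\in C$.} We use induction on $|W|$. Among the minimal elements of $W$ outside $C$, choose $z$ with $e=z^-$ minimal. Then $x\le e$ and $e\notin W$. Let $\Phi=\Phi_e\subseteq B\setminus E$.

The set $W\setminus\Phi$ is an up-set. Indeed, let $w\in W$ lie below an element of $\Phi$, and let $z'\le w$ be minimal in $W$. Neither $w$ nor $z'$ is in $C$, as they would lie below $e$. Hence $z'^-\le w^-\le e$, and the choice of $e$ gives $w\in\Phi$.

A point $b\in B\setminus E$ has the same measure in $B$ as in the amalgam, because $\up b\setminus\{b\}$ is generated by elements of $B$. So $\pi(W\cap\Phi)\ge0$ by Lemma \ref{L:closed}(2) and \eqref{E:abel}. If $W\setminus\Phi$ has an element of height at most $t$, we conclude by induction. Otherwise $W$ is generated by elements of $\Phi$, and we use goodness of $B$ at $e$.

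\emph{Case 2: $x\in B\setminus E$.} Put $y=x^+$, and let $w\notin B$ be minimal in $W$. Then $y<w$ and $y\notin W$.

Suppose that $W\cap\up y$ has at least two minimal elements of height at most $t$. The amalgam is good at $y$ by Case 1, and the weight of $\pi$ is $R_{\tau(y)}$-bounded. Lemma \ref{L:meet} gives $\pi(W\cap\up y)\ge\pi(\up y)$. Thus $\pi(W)\ge\pi(W\cup\up y)\ge R^{t+1}$, because $W\cup\up y$ is generated by elements of $B$.

Otherwise $W=W'\cup\up w$, where $W'$ is generated by elements of $B$. Let $v\in W'\cap\up w$ have height at most $t$, say $v\ge z\in B\cap W$. Then $z\vee y\le v$ lies in $W\cap\up y$, hence above $w$. As $z\vee y\in B$, it lies above $w^+$. It follows that
\[\pi(W)=\pi(W'\cup\up w^+)+\big(\pi(\up w)-\pi(\up w^+)\big).\]
Both terms are non-negative. If $\tau(w^+)\le t$, the first is at least $R^{t+1}$ by goodness of $B$. Otherwise the second is.
\end{proof}

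\section{Decline and fall}

We now follow Hrushovski's method \cite{Hr93}, bounding the number of realisations of codes in the manner of \cite{BMZ07}. The usual counting arguments need submodularity for arbitrary sets, so we replace them by Lemma \ref{L:count}.

A \emph{structure} consists of a set $S$, a lattice $L$ with heights as above, and a set of edges between $S$ and the proper elements of $L$. The language contains $\wedge,\vee,\bot,\top$, the heights and adjacency. For a finite structure $A$, let $|A|$ be the number of its elements other than $\bot$ and $\top$, and let $e(A)$ be its number of edges. Put
\[\Delta(A)=\Delta(L(A))+2|S(A)|-e(A),\qquad\delta(A)=\Delta(A)-|A|,\]
and $\delta(B/A)=\delta(B)-\delta(A)$ for $A\subseteq B$.

A substructure $A$ is \emph{closed} if no larger substructure has smaller $\Delta$. It is \emph{self-sufficient} in $C$, written $A\le C$, if no larger substructure of $C$ has smaller $\delta$. Self-sufficient substructures are closed, and the lattice of a closed substructure is closed. In the definitions of \emph{unlinked} and \emph{free} we now also forbid edges between $A\setminus B$ and $B\setminus A$.

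Proposition \ref{P:submod} carries over to structures whose lattice is good. In particular, for closed $A$,
\begin{equation}\label{E:submod}
\delta(\gen{A\cup B}/A)\le\delta(B/A\cap B),\quad\text{with equality exactly when $A$ and $B$ are free.}
\end{equation}
Hence $A\le C$ implies $A\cap B\le B$ for all $B\subseteq C$. It follows that self-sufficiency is transitive and preserved by intersections.

Let $\K$ be the class of finite structures whose lattice is good and whose substructures all have $\delta\ge0$. If $A\le B$ and $A\subseteq C$ are in $\K$, the free amalgam $B\otimes_AC$ has a good lattice by Proposition \ref{P:amalgam}. A substructure $X\supseteq C$ satisfies $\delta(X/C)=\delta(X\cap B/A)\ge0$. So $C\le B\otimes_AC$, and by \eqref{E:submod} the amalgam lies in $\K$.

In $\K$ we have $|\gen X|\le\Delta(\gen X)\le\gamma|X|$. The structures whose finitely generated substructures are in $\K$ therefore form a universal class, which we also denote by $\K$. In such a structure, a finite set $X$ lies in a least self-sufficient substructure $\cl(X)$. It is finite and algebraic over $X$. Every proper substructure of $\cl(X)$ containing $X$ has strictly larger $\delta$. The function $d(X)=\delta(\cl(X))$ is monotone and, by \eqref{E:submod}, submodular. We write $d(X/Y)=d(XY)-d(Y)$.

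\begin{lemma}\label{L:count}
Let $N_0,X_1,\dots,X_m$ be substructures of a finite $C\in\K$. For each $i$, let $t_i\in X_i\setminus\{\bot,\top\}$ belong to no other $X_j$. Then there is a substructure $N\supseteq N_0$ such that:
\begin{enumerate}
\item $\delta(N)+|\{i:t_i\in N\setminus N_0\}|\le\delta(N_0)$;
\item if $X_i\not\subseteq N$, then $\delta(X_i/X_i\cap N)\ge0$, with equality only if $X_i$ and $N$ are free.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\psi(X)=\delta(X)+|\{i:t_i\in X\}|$, and take $N\supseteq N_0$ maximal with $\psi(N)\le\psi(N_0)$. For $X\supsetneq N$ we have $1\le\psi(X)-\psi(N)\le\Delta(X)-\Delta(N)$, so $N$ is closed. Take $X=\gen{N\cup X_i}$. At most one element of $X_i\setminus N$ is among the $t_j$, so
\[1\le\psi(X)-\psi(N)\le\Delta(X)-\Delta(N)-|X_i\setminus N|+1\le\delta(X_i/X_i\cap N)+1.\]
The last inequality is strict unless $X_i$ and $N$ are free.
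\end{proof}

Consider a proper extension $A\subset A\cup Z$ in $\K$, with $Z$ finite and disjoint from $A$. Suppose that $\delta(A\cup Z/A)=0$, and that $\delta(X/A)>0$ for all substructures $X$ strictly in between. The \emph{attachments} of $Z$ are the elements $z^\pm\in A$ for $z\in Z\cap L$, together with the elements of $A$ adjacent to $Z$. If they generate $A$, the isomorphism type of the extension is a \emph{code}.

In general, let $F$ be the substructure generated by the attachments. Then $F\subset F\cup Z$ is a code, and $A\cup Z=(F\cup Z)\otimes_FA$. Indeed, a join $u\vee v\in A$ equals $u^+\vee v^+$, and a join $j=u\vee a\notin A$ with $a\in A$ equals $u\vee j^-$; the same holds dually for meets. So $F\cup Z$ is a substructure, and $X\mapsto A\cup X$ matches the intermediate substructures of the two extensions.

Given a code $F\subset F\cup Z$ and an embedding of $F$ in $M$, a \emph{copy over $F$} is the image of $Z$ under an embedding of $F\cup Z$ which extends it.

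\begin{remark}\label{R:copy}
Suppose that $F\subseteq A\le M$. By \eqref{E:submod}, a copy $Z$ over $F$ which is not contained in $A$ is disjoint from $A$. Moreover $A\cup Z$ is then the free amalgam over $F$, and it is self-sufficient.
\end{remark}

\begin{lemma}\label{L:copies}
Let $A\le C\in\K$ and $F\not\subseteq A$. Among pairwise disjoint copies of a code over $F$, at most $3\gamma|F|$ meet $A$.
\end{lemma}

\begin{proof}
We may assume that $C$ is finite. Let $A'\le C$ and $F'\supseteq F$ be arbitrary. Apply Lemma \ref{L:count} to $N_0=\gen{A'\cup F'}$ and to the $X_i=F\cup Z_i$ for the copies $Z_i\not\subseteq A'$, choosing $t_i\in Z_i\setminus A'$. The number of $t_i$ in $N$ is at most
\[|N_0\setminus A'|+\delta(N_0/A')=\Delta(N_0)-\Delta(A')\le\Delta(F').\]
For the other indices, (2) forces $X_i\cap N=F$, with $X_i$ and $N$ unlinked. Taking $A'=A$ and $F'=F$, we see that at most $\gamma|F|$ copies meet $A$ without being contained in it.

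It remains to count the copies inside $A$. Some attachment $f$ lies outside $A$. If it is attached by an edge, each copy contains a neighbour of $f$. By \eqref{E:submod}, $f$ has at most $\delta(\gen f)\le\gamma$ neighbours in $A$.

Otherwise, up to duality, each copy contains some $z$ such that $f$ is the least element of $F$ above $z$. Let $f'$ be the greatest element of $A$ below $f$, and put $F'=\gen{F\cup\{f'\}}$. For a copy $Z_i\subseteq A$ we have $z\le f'<f$. So $F\cup Z_i$ and $F'$ cannot be unlinked with intersection $F$. Taking for $A'$ the trivial structure, we find at most $\Delta(F')\le2\gamma|F|$ such copies.
\end{proof}

Enumerate the codes as $c_1,c_2,\dots$, and put $\mu(c_j)=6\gamma|F|+j$, where $F$ is the base of $c_j$. Let $\K_\mu$ be the class of those $M\in\K$ which contain at most $\mu(c)$ pairwise disjoint copies of each code $c$ over each embedding of its base. It is a universal class. A proper extension $A\le B$ is \emph{minimal} if no self-sufficient substructure of $B$ lies strictly in between.

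\begin{prop}\label{P:collapse}
Let $A\le B$ be a minimal extension of finite structures in $\K$, let $Y=B\setminus A$, and let $A\subseteq M\in\K_\mu$. Suppose that $C=B\otimes_AM$ contains more than $\mu(c_j)$ disjoint copies of $c_j$ over some $F$. Then one of the following holds:
\begin{enumerate}
\item $F\subseteq A$ and $Y$ is one of the copies;
\item $F\not\subseteq M$ and $j<|Y|$.
\end{enumerate}
If moreover $A\le M$ and $B\in\K_\mu$, then $B$ embeds self-sufficiently in $M$ over $A$.
\end{prop}

\begin{proof}
We may assume that $M$ is finite. Suppose that $F\subseteq M$. Some copy $Z$ is not contained in $M$. By Remark \ref{R:copy}, $Z\subseteq Y$ and $\delta(A\cup Z/A)=\delta(M\cup Z/M)=0$. So $Z=Y$ by minimality. The base $F$ is generated by the attachments of $Y$ in $M$, which lie in $A$. This is (1).

If $F\not\subseteq M$, Lemma \ref{L:copies} bounds the number of copies by $3\gamma|F|+|Y|$. This gives (2).

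Now assume $A\le M$ and $B\in\K_\mu$, so that $B\le C$. If $F$ were contained in neither $B$ nor $M$, Lemma \ref{L:copies} would allow at most $6\gamma|F|$ copies. If $F\subseteq M$, then $F\subseteq A$. So $F\subseteq B$ in any case, and some copy $Z'$ is not contained in $B$. By Remark \ref{R:copy}, $Z'\subseteq M\setminus A$ and $F$ is generated by the attachments of $Z'$ in $B$. These lie in $A$, so we are in case (1). Then $A\cup Z'$ is self-sufficient in $M$ and isomorphic to $B$ over $A$.
\end{proof}

Call $M\in\K_\mu$ \emph{rich} if, for all finite $A\le M$ and $A\le B\in\K_\mu$, there is a self-sufficient embedding of $B$ in $M$ over $A$. By Proposition \ref{P:collapse}, the finite members of $\K_\mu$ have the amalgamation property for self-sufficient embeddings. So a rich structure exists. Isomorphisms between finite self-sufficient substructures of two rich structures form a back-and-forth system.

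Let $T^n$ be the theory stating that $M\in\K_\mu$, that $S$ is infinite, and that
\[(F\cup Z)\otimes_FM\notin\K_\mu\]
for every code $F\subset F\cup Z$ and every embedding of $F$ in $M$. The last condition is elementary. By Proposition \ref{P:collapse}, only finitely many codes can witness it. So it is witnessed over a substructure of $M$ with boundedly many generators, and these have finitely many isomorphism types.

\begin{theorem}\label{T:theory}
The theory $T^n$ is complete and its $\omega$-saturated models are rich. The sort $S$ is strongly minimal, and every element is interalgebraic with a finite tuple from $S$. Morley rank is given by $d$.
\end{theorem}

\begin{proof}
A rich structure $M$ is a model. It contains arbitrarily many isolated points of $S$. If $(F\cup Z)\otimes_FM$ were in $\K_\mu$, richness would give a copy of $Z$ outside any finite $A\le M$ containing $F$, hence infinitely many disjoint copies.

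Next we make two observations about an arbitrary model. First, $d(x/A)=0$ implies $x\in\acl(A)$. Indeed, $\cl(Ax)$ is reached from $\cl(A)$ by a tower of minimal extensions of predimension $0$. At each step, distinct new copies are disjoint by Remark \ref{R:copy}, so there are finitely many.

Second, let $z\in L$ be proper, and let $c$ be the code adding one neighbour to $z$. Case (2) of Proposition \ref{P:collapse} cannot occur when $|Y|=1$. So $z$ has exactly $\mu(c)>\gamma$ neighbours. A self-sufficient substructure not containing $z$ has at most $\gamma$ of them. Hence $z$ lies in the closure of its neighbours, and these have dimension $0$ over $z$.

Let $M$ be an $\omega$-saturated model, with $A\le M$ and $A\le B\in\K_\mu$ finite. Embed $B$ self-sufficiently in a rich structure, and replace it by the closure of $B$ together with the neighbours of its proper lattice elements. Then $B=\cl(S(B))$. So $B$ is reached from $A$ by first adding isolated points of $S$, one at a time and self-sufficiently, and then making minimal extensions of predimension $0$.

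A step of the first kind can be realised in $M$. By saturation, $S$ has a point which is not algebraic over the current structure. This point has dimension $1$, so it is isolated and the extension is self-sufficient. For a step of the second kind, the axioms say that the free amalgam with $M$ is not in $\K_\mu$, and Proposition \ref{P:collapse} gives the embedding. Thus $M$ is rich, and $T^n$ is complete.

Over a finite self-sufficient $A$, all points $s\in S$ with $d(s/A)=1$ have the same type, and the others are algebraic. So $S$ is strongly minimal and $d$ is its dimension. By the second observation, $d$ is Morley rank in both sorts.
\end{proof}

\section{Mind the step}

We work in a saturated model of $T^n$.

\begin{lemma}\label{L:indep}\leavevmode
\begin{enumerate}
\item Two finite self-sufficient substructures are independent over their intersection if and only if they are free and their union is self-sufficient.
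\item Let $A$ and $B$ be algebraically closed and independent over $O=A\cap B$. Then they are unlinked, and $A\cup B$ contains the closure of each of its finite subsets.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{E:submod} and Theorem \ref{T:theory}. For (2), let $X_0\subseteq A\cup B$ be finite. Choose a finite $O_0\subseteq O$ with $X_0\ind_{O_0}O$, and put $X=\cl(X_0O_0)$. Then $X\ind_{X\cap O}O$. The self-sufficient structures $X\cap A$ and $X\cap B$ are therefore independent over $X\cap O$. By (1) they are unlinked and their union is $X$.
\end{proof}

The upper bound comes from producing a long chain, as in the free pseudospace \cite{Te,BMZ14}.

\begin{prop}\label{P:ladder}
If $T^n$ has an $m$-ladder with $m\ge2$, then $m\le n$.
\end{prop}

\begin{proof}
We use the notation of Remark \ref{R:ladder}. Choose a finite $X_0\subseteq A_0\cup D$ witnessing the dependence of $A_0$ and $D$ over $O$, and a finite $O_0\subseteq O$ with $X_0\ind_{O_0}O$. By Lemma \ref{L:indep}(2), the closure $X=\cl(X_0O_0)$ is contained in $(P\cup Q)\cap U=A_0\cup D'$.

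The structures $X\cap A_0$ and $X\cap D'$ are self-sufficient, with union $X$ and intersection $X\cap O$. They are not unlinked. Otherwise they would be independent over $X\cap O$, and hence over $O$, because $X\ind_{X\cap O}O$. There is no edge between them outside $O$, since it would join $P\setminus C_1$ to $Q\setminus C_1$. So there are comparable elements $x\in X\cap A_0$ and $z\in X\cap D'$ with no element of $X\cap O$ between them.

Say $x<z$; the other case is dual. No $o\in O$ lies between them either, because $X$ and $\cl((X\cap O)\cup\{o\})$ are unlinked by Lemma \ref{L:indep}(1). In particular $z\neq\top$.

Let $x_i$ be the greatest element of $A_i$ below $z$. Then $x_{-1}<x_0$. Suppose that $x_{i-1}<x_i$, with $i<m$. The sets $\acl(A_iC_{i+1})$ and $\acl(C_{i+1}D)$ are independent over $C_{i+1}$, and they contain $x_i$ and $z$ respectively. So there is $y\in C_{i+1}$ with $x_i\le y\le z$. As $x_i\notin A_{i-1}=A_i\cap C_{i+1}$, we have $x_i<y\le x_{i+1}$. Thus $x_0<\dots<x_m$ is a chain of proper elements, and $m\le n$.
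\end{proof}

\begin{theorem}\label{T:degree}
The theory $T^n$ is $n$-ample and not $(n+1)$-ample. The same holds for the strongly minimal structure induced on $S$.
\end{theorem}

\begin{proof}
By Proposition \ref{P:ladder} and Section 1, it remains to find an $n$-ample tuple.

By \eqref{E:chain}, adding an element to a chain increases $\delta$. So a chain $a_0<\dots<a_n$ of proper elements contains no copy of a code, and lies in $\K_\mu$. Embed it self-sufficiently, and work over an infinite set $I\subseteq S$ which is independent over it. Any subchain, together with any finite part of $I$, is self-sufficient.

By \eqref{E:chain}, the rank of $a_j$ over some of the earlier $a_i$ depends only on the last of them. It is strictly larger over none of them than over $a_0$. This gives conditions (2) and (3) of Definition \ref{D:ample}.

For (1), let $P$ be the structure formed by $a_0,\dots,a_{i-1}$ and a finite part of $I$. Put
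\[H_1=P\cup\{a_i\},\qquad H_2=P\cup\{a_{i+1}\},\qquad H=H_1\cup H_2.\]
Let $b$ be algebraic over both $H_1$ and $H_2$, and put $X_l=\cl(H_lb)$ for $l=1,2$. Then $\delta(X_l/H_l)=0$, and $X_l\cap H=H_l$ because $d(H/H_l)>0$. By Lemma \ref{L:indep}(1), $X_l$ and $H$ are free, and $X_l\cup H$ is self-sufficient with the same predimension as $H$.

Put $N=X_1\cap X_2$. Then $N\cap H=P$. The structure $N\cup H=(X_1\cup H)\cap(X_2\cup H)$ is self-sufficient, with $\delta(N\cup H/H)=0$. For $z\in N\setminus P$, the nearest elements of $H$ above and below $z$, and the neighbours of $z$ in $H$, lie in both $H_1$ and $H_2$. So they lie in $P$. Hence $N$ and $H$ are free, and $\delta(N/P)=0$. Therefore $b\in N$ is algebraic over $P$.
\end{proof}

\section{Groups, absent and present}

Hrushovski excluded groups by means of flatness \cite{Hr93}, which is not available here. Instead we count along a Morley sequence, an idea taken from the proof of \cite[Lemme 5.1]{BMW}. Here triangles are counted against edges.

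Recall that a strongly minimal theory has the \emph{definable multiplicity property} (DMP) if Morley rank and degree are definable in families.

\begin{theorem}\label{T:nogroup}
The theory $T^n$ interprets no infinite group. The structure induced on $S$ has the DMP.
\end{theorem}

\begin{proof}
Suppose that $G$ is a connected interpretable group of rank $r>0$. Choose a finite self-sufficient $A$ over which $G$ is defined, and over which its generic element $g$ is interalgebraic with a real tuple $b$. Take independent generics $g_1,\dots,g_m$ over $A$. For $i<j$, choose $b_{ij}$ such that $(g_i^{-1}g_j,b_{ij})$ has the type of $(g,b)$ over $A$. The $b_{ij}$ are pairwise independent over $A$. For $i<j<k$, the structure $B_{ijk}=\cl(Ab_{ij}b_{jk}b_{ik})$ has dimension $2r$ over $A$.

We claim that $B_{ijk}$ has an element $t_{ijk}$ which is not algebraic over any of $Ab_{ij}$, $Ab_{jk}$ and $Ab_{ik}$. Otherwise $B_{ijk}$ is the union of its intersections with these three algebraic closures. By Lemma \ref{L:indep}(1), they are pairwise free over $X=B_{ijk}\cap\acl(A)$. Then each is free from the union of the other two, and $\delta(B_{ijk}/X)=3r$, a contradiction.

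Two distinct structures $B_{ijk}$ are independent over $Ab_{uv}$ if they share the indices $u<v$, and over $A$ if they share at most one index. So $t_{ijk}$ belongs to no other of them. Apply Lemma \ref{L:count} to the $B_{ijk}$, with $N_0$ generated by $A$ and all the $b_{ij}$. If $B_{ijk}\not\subseteq N$, then $B_{ijk}\cap N$ is a proper substructure containing $Ab_{ij}b_{jk}b_{ik}$. Its predimension is larger than that of $B_{ijk}$, contrary to part (2) of the lemma. So $N$ contains every $t_{ijk}$, and
\[\binom m3\le|N_0|+\delta(N_0)=\Delta(N_0)\le\gamma\,(|A|+m^2|b|).\]
This fails for large $m$.

For the DMP, recall that Morley rank is definable. It therefore suffices to show that every type of rank $k$ over a model $M$ contains a formula belonging to a definable family of sets of rank $k$ and degree one. Let $\bar x$ realise the type. Choose a finite $A\le M$ with $\bar x\ind_AM$ such that $B=\cl(A\bar x)$ meets $M$ in $A$. Then $\delta(B/A)=k$, and $\delta(X/A)>0$ whenever $A\subsetneq X\subseteq B$.

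Let $A'$ be any embedded copy of $A$, let $M'\supseteq A'$ be finite and self-sufficient, and let $B'$ be an embedded copy of $B$ over $A'$. By \eqref{E:submod},
\[d(B'/M')\le\delta(B'/B'\cap M')\le k.\]
If equality holds, then $B'\cup M'$ is the free amalgam over $A'$ and is self-sufficient, which determines the type of $B'$ over $M'$. So the definable set of images of $\bar x$ under such embeddings has rank at most $k$, and it has degree one when its rank is $k$. The sets of rank $k$ among these form the required family.
\end{proof}

This completes the proof of Theorem A. To put groups back in, we use the fusion.

\begin{fact}[{\cite{Hr92}, \cite[Section 5 and Th\'eor\`eme C]{BMW}}]\label{F:fusion}
Two countable strongly minimal theories $T_0$ and $T_1$ with the DMP, in disjoint languages, have a common strongly minimal expansion $T^\sharp$. It carries its own notion of self-sufficiency, and has the following properties.
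\begin{enumerate}
\item Algebraically closed sets are self-sufficient, and so are intersections of self-sufficient sets.
\item Two algebraically closed sets are independent over their intersection if and only if they are so in both $T_0$ and $T_1$ and their union is self-sufficient.
\item Every connected definable group is, modulo a finite kernel, isomorphic to the product of a group interpretable in $T_0$ and a group interpretable in $T_1$.
\end{enumerate}
\end{fact}

\begin{theorem}\label{T:fusion}
Let $T_0$ be a countable locally modular strongly minimal theory with the DMP. Let $T_1$ be the theory induced by $T^n$ on $S$, with a countably infinite independent set named. Then the fusion $T^\sharp$ has degree exactly $n$. Every connected group definable in $T^\sharp$ is, modulo a finite kernel, isomorphic to a group interpretable in $T_0$.
\end{theorem}

\begin{proof}
The statement on groups follows from Theorem \ref{T:nogroup} and Fact \ref{F:fusion}(3). The theory $T^\sharp$ is $n$-ample by Theorem \ref{T:degree} and Lemma \ref{L:expansion}.

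Suppose that $T^\sharp$ is $m$-ample with $m\ge2$. Adding independent parameters, we obtain an $m$-ladder whose base $O$ is a model. We use the notation of Remark \ref{R:ladder}, in the sense of $T^\sharp$. By Fact \ref{F:fusion}, the set $A_0\cup D'=(P\cup Q)\cap U$ is self-sufficient. Since $A_0$ and $D'$ are dependent over their intersection $O$, they are dependent in $T_0$ or in $T_1$. Over a model, the pregeometry of $T_0$ is modular, so they are independent in $T_0$. Hence they are dependent in $T_1$.

By Fact \ref{F:fusion}(2), we also have $A_i\ind_{C_{i+1}}D'$ in $T_1$ for all $i<m$. So the sets $A_i$, $C_i$ and $D'$ form an $m$-ladder in $T_1$. Every element of a model of $T^n$ is interalgebraic with a tuple from $S$, so their algebraic closures form an $m$-ladder in $T^n$. Proposition \ref{P:ladder} gives $m\le n$.
\end{proof}

\begin{question}
Can a connected non-nilpotent group of finite Morley rank have finite degree? By \cite{Pi95} its degree would be at least $2$. It would interpret no infinite field, so its existence would refute the Cherlin--Zilber conjecture.
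\end{question}

\end{document}
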